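\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\tT}{\widetilde{\mathcal{T}}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Homeomorphism and diffeomorphism of nearby Lagrangians]{Homeomorphism and diffeomorphism types of nearby Lagrangians}
\author{Claude}
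\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a closed exact Lagrangian in the cotangent bundle of a closed $n$-manifold $N$. We prove that the projection $L\to N$ has trivial smooth normal invariant, and that it is homotopic to a homeomorphism when $n\geq5$. There is no assumption on the fundamental group.

When $N$ is simply connected and $n\geq 5$ we prove that the projection is homotopic to a diffeomorphism, except that for $n\equiv1\pmod4$ we do not exclude a connected sum with the Kervaire sphere.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a closed connected smooth manifold of dimension $n$, let $L\subset T^*N$ be a closed exact Lagrangian submanifold, and let $p\colon L\to N$ be the projection. Fukaya, Seidel and Smith \cite{FSS} and Nadler \cite{Nad} showed, under additional hypotheses, that $p$ is a homology equivalence. Kragh \cite{Kr} used a fiber-wise Poincar\'e duality to give a short proof that $p$ is a homology equivalence and an isomorphism on fundamental groups when the Maslov class vanishes. By work of Abouzaid and Kragh \cite{Ab,Kr13,AK}, the map $p$ is always a simple homotopy equivalence. A recent preprint \cite{OAI} gives an example in which $L$ is not Hamiltonian isotopic to the zero section, but there $L$ is diffeomorphic to $N$. The question remains whether $p$ is always homotopic to a diffeomorphism.

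Surgery theory gives two obstructions. The first is the normal invariant of $p$ in $[N,G/O]$. It vanishes for odd-dimensional spheres by Abouzaid \cite{AbFr} and Ekholm, Kragh and Smith \cite{EKS}. In general Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK} showed that it is $2$-torsion, and Porcelli and Smith \cite{PS} showed that it is a multiple of the Hopf class $\eta$. Its vanishing was open already for $N=S^{10}$, see \cite{AG}. The second obstruction lies in $L^s_{n+1}(\Z[\pi_1N])$, and both \cite{AACK} and \cite{AG} leave it unconstrained. We prove the following three theorems.

\begin{theorem}\label{thm:1}
If $n\geq5$, then $p\colon L\to N$ is homotopic to a homeomorphism.
\end{theorem}

\begin{theorem}\label{thm:2}
In every dimension the normal invariant of $p$ vanishes in $[N,G/O]$.
\end{theorem}

\begin{theorem}\label{thm:3}
Suppose that $n\geq5$ and that $\pi_1N$ is trivial or, more generally, finite of odd order. If $n\not\equiv1\pmod4$, then $p$ is homotopic to a diffeomorphism. If $n\equiv1\pmod4$, then $p$ is homotopic either to a diffeomorphism, or to a diffeomorphism $L\to N\#\Sigma$ followed by the collapse map, where $\Sigma$ is the Kervaire sphere.
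\end{theorem}

\begin{corollary}\label{cor:cot}
Closed connected manifolds of dimension $n\geq5$ with symplectomorphic cotangent bundles are homeomorphic. If they are simply connected and $n\not\equiv1\pmod4$, then they are diffeomorphic.
\end{corollary}

For example, the cotangent bundle of an exotic $7$-sphere is not symplectomorphic to $T^*S^7$.

\begin{remark}
We do not prove that $p$ is always homotopic to a diffeomorphism. For $n\geq5$, Theorems \ref{thm:1} and \ref{thm:2} reduce that question to one element in the image of the assembly map to $L^s_{n+1}(\Z[\pi_1N])$. We do not know whether this element acts trivially for general fundamental groups, or in the Kervaire case.
\end{remark}

Our symplectic input is the existence of twisted generating functions of tube type, due to Abouzaid, Courte, Guillermou and Kragh \cite{ACGK}, in the form given in \cite{AACK}. The difference function of such a generating function is odd under an involution, and its critical set is $L$ because $L$ is embedded. The involution produces a cobordism from the chains of $L$ to the chains of $N$ which satisfies Poincar\'e duality over each cell of $N$ and is globally a simple $h$-cobordism. This is a relative of the duality in \cite{Kr} and of the duality sequence in \cite{EES}, and the pairing is of the kind used by Browder and Livesay \cite{BL}. The cobordism is only symmetric, whereas surgery needs a quadratic one. The two notions agree for globally contractible complexes, by the principle behind the visible $L$-theory of Weiss \cite{We}, and this gives Theorem \ref{thm:1}.

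By \cite{AACK} the normal invariant is a twisted version of the gradient $\chi$ of a family of tube functions. For Theorem \ref{thm:2} we show that the fourth and second smash powers of $\chi$ agree $\Z/4$-equivariantly. This identity was suggested by the cyclotomic trace \cite{BHM}, but its proof is elementary. A computation in Burnside rings shows that no non-trivial element of the $2$-primary cokernel of $J$ satisfies it. The remaining part of $\chi$ is controlled through $K(\Z)$, following B\"okstedt \cite{Bo}.

The paper is organized as follows. In Section \ref{sec:gf} we recall the generating functions and construct the odd function. In Section \ref{sec:dual} we construct the quadratic cobordism. Section \ref{sec:id} proves the identity for $\chi$, Section \ref{sec:cok} treats the cokernel of $J$, and Section \ref{sec:nu} shows that the twisted derivative vanishes. The reader interested only in Theorem \ref{thm:1} can skip these three sections. In Section \ref{sec:proofs} we compute a signature and prove the theorems.

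\section{Twisted generating functions and odd functions}\label{sec:gf}

A \emph{tube function} on a Euclidean space is a $C^1$ function $g$ which satisfies $g(\lambda v)=\lambda^2g(v)$ for $\lambda>0$, has no critical point except $0$, and can be deformed through such functions to a non-degenerate quadratic form. Its \emph{index} is the index of that form. By Euler's identity $0$ is a regular value of $g$ on the unit sphere. Hence the sets
\[
S_-(g)=\{v: |v|=1,\ g(v)\leq0\}
\]
form a locally trivial bundle as $g$ varies, and $S_-(g)\simeq S^{a-1}$ if $g$ has index $a$.

Let $\T_d$ be the space of tube functions on $\R^d$, with the $C^1$ topology on the unit ball. Let $\QQ_d\subset\T_d$ consist of the quadratic forms whose gradient is an orthogonal matrix. Then $\QQ=\coprod\QQ_d$ and $\T=\coprod\T_d$ are monoids under direct sum, and we write $\M=B(\T,\QQ,*)$ for the bar construction.

A \emph{twisted family} over a compact space $B$ consists of a finite ordered open cover $(B_i)$ and maps $g_i\colon B_i\to\T_{d_i}$ and $q_{ij}\colon B_i\cap B_j\to\QQ_{d_j-d_i}$, for $i<j$, such that $g_j=g_i\oplus q_{ij}$. With a partition of unity it defines a classifying map $B\to\M$. Conversely, a point of $\M$ is a convex combination of a chain $g,\ g\oplus q,\ g\oplus q\oplus q',\dots$. So every map $B\to\M$ gives a twisted family, whose $d$-th open set is the set where a function of $d$ variables occurs with positive weight.

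Fix $k\geq\max d_i$, and in the $i$-th chart write $u=(u',u'')\in\R^{d_i}\times\R^{k-d_i}$. Glue the bundles $B_i\times\R^k$ to a Euclidean vector bundle $E\to B$ by identifying $u$ in chart $j$ with $(1\oplus\nabla q_{ij}\oplus1)u$ in chart $i$. The formula
\[
s_\infty(u)=(\nabla g_i(u'),u'')
\]
defines a map $E\to\R^k$ which is a fiber homotopy trivialization away from the zero section. In particular $E$ is orientable. The class of $(E,s_\infty)$ in $[B,G/O]$ is induced by a map $\nu\colon\M\to G/O$, called the \emph{twisted derivative}. We use the following results.

\begin{proposition}[{\cite[Section 3 and Theorems 1--3]{AACK}, building on \cite{ACGK}}]\label{prop:input}
There are a twisted family $(N_i,g_i,q_{ij})$ over $N$, with smooth $q_{ij}$, and functions $f_i\colon N_i\times\R^{d_i}\to\R$ with the following properties.
\begin{enumerate}
\item[(a)] We have $f_j=f_i\oplus q_{ij}$. The fiber-wise gradient $\nabla f_i$ is continuous, and $|\nabla f_i-\nabla g_i|=o(|v|)$ as $v\to\infty$, locally uniformly on $N_i$.
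\item[(b)] The function $f_i$ generates $L$ over $N_i$. That is, $f_i$ is smooth near the zero set of $\nabla f_i$, this set is cut out transversely, and $(x,v)\mapsto(x,\partial_xf_i)$ maps it diffeomorphically onto $p^{-1}(N_i)$.
\item[(c)] If $m\colon N\to\M$ classifies the family, then $\nu\circ m$ is the normal invariant of $p$.
\end{enumerate}
Moreover, the map $\nu\colon\M\to G/O$ is $2$-torsion.
\end{proposition}

Let $\QQ_\infty\simeq\Z^2\times BO$ and $\T_\infty$ be the mapping telescopes of right multiplication by a fixed form of index $2$ in $\QQ_4$. The monoid $\QQ$ acts on $\QQ_\infty$ from the left by weak equivalences. Therefore $\T_\infty\simeq B(\T,\QQ,\QQ_\infty)\to\M$ is a quasi-fibration with fiber $\QQ_\infty$. The inclusion $\QQ_\infty\to\T_\infty$ is a bijection on components, so $\M$ is connected. On the base component of $\T_\infty$ the reduced homology of $S_-(g)$ is a rank one local system, which on $BO$ is the orientation system. Let $\tT$ be the corresponding double cover. We obtain a homotopy fiber sequence
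\begin{equation}\label{eq:fib}
BSO\longrightarrow\tT\longrightarrow\M .
\end{equation}
The base component of $\T_\infty$ is a model for Waldhausen's stable tube space \cite{Wald}, see \cite{AACK} and \cite[Sections 2.1 and 3.1]{AG}. Its double cover $\tT$ is simply connected, and B\"okstedt \cite{Bo} proved that the first map in \eqref{eq:fib} is a rational equivalence. Hence
\begin{equation}\label{eq:rat}
\widetilde H_*(\M;\Q)=0 .
\end{equation}
We use \eqref{eq:rat} only for the case $n\equiv3\pmod 4$ of Theorem \ref{thm:3}.

\begin{lemma}\label{lem:diag}
Let $g$ be a tube function on $U$, and let
\[
\Lambda(g)=\{(v,w)\in U\times U:(v,w)\neq0,\ g(v)\leq g(w)\}.
\]
The diagonal map $U\setminus0\to\Lambda(g)$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The spaces $\Lambda(g)$ form a locally trivial bundle as $g$ varies, so we may assume $g(v)=|v_+|^2-|v_-|^2$. Then $(v,w)\mapsto v_-+w_+$ is a homotopy equivalence $\Lambda(g)\to U\setminus0$, and it is a left inverse of the diagonal.
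\end{proof}

On $E\times\R^k$ consider the involution $\iota(u,y)=(u,-y)$. We call a function \emph{odd} if it changes sign under $\iota$. For any twisted family put
\begin{equation}\label{eq:delta}
\delta_\infty(u,y)=\tfrac12\bigl(g_i(u'+y')-g_i(u'-y')\bigr)+\langle u'',y''\rangle .
\end{equation}
A quadratic form $q$ satisfies $\frac12(q(u+y)-q(u-y))=\langle\nabla q(u),y\rangle$. So \eqref{eq:delta} is independent of $i$ and defines an odd function on $E\times\R^k$. It is a tube function on each fiber, and $\nabla_y\delta_\infty|_{y=0}=s_\infty$.

\begin{proposition}\label{prop:odd}
Take the twisted family of Proposition \ref{prop:input}, and let $X\to N$ be the unit ball bundle of $E\times\R^k$. There is a smooth odd function $\delta\colon X\to\R$ such that:
\begin{enumerate}
\item on $\partial X$ the values and fiber-wise gradients of $\delta$ are as close as we wish to those of $\delta_\infty$;
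\item the map $s=\nabla_y\delta|_{y=0}$ is transverse to $0$, its zero set is identified with $L$ over $N$, and $\delta=\langle s,y\rangle$ near $L=s^{-1}(0)\times0$;
\item $\delta$ has no critical points outside $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $\delta$ by \eqref{eq:delta} with $f_i$ in place of $g_i$. At a critical point we have $u''=y''=0$, and $u'\pm y'$ are fiber-wise critical points of $f_i$ which define the same covector. By Proposition \ref{prop:input}(b) they are equal. So the critical set is $s^{-1}(0)\times0\cong L$.

Replacing $\delta(x,z)$ by $\rho^{-2}\delta(x,\rho z)$ for large $\rho$ gives (1). The function is smooth near its fiber-wise critical set, and we may smooth it elsewhere, keeping it odd and creating no critical points. Near $L$ we use coordinates $(l,s,y)\in L\times\R^k\times\R^k$, in which $\delta=\langle s,y\rangle+O(|y|^3)$. Cutting off the error term in a small neighborhood of $L$ changes the gradient by $O(|(s,y)|^2)$. This creates no critical points and gives (2).
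\end{proof}

Let $X'=L\times D^{2k}$ be a small tubular neighborhood of $L$ in the coordinates $(l,s,y)$. Put
\[
\partial_\pm X=\partial X\cap\{\pm\delta\geq0\},\qquad
\partial_\pm X'=\partial X'\cap\{\pm\delta\geq0\},\qquad
Z_\pm=\overline{X\setminus X'}\cap\{\pm\delta\geq0\}.
\]
By (1), $\partial_-X\to N$ is a fiber bundle, isotopic to the one defined by $\delta_\infty$. By Lemma \ref{lem:diag}, applied to $g_i\oplus\frac12|u''|^2$, the inclusion
\begin{equation}\label{eq:sphere}
S(E)\subset\partial_-X
\end{equation}
of the unit sphere bundle is a homotopy equivalence on each fiber.

\begin{lemma}\label{lem:collar}
The manifold $Z_-$ is a collar on $\partial_-X$. In particular $\partial_-X\subset Z_-$ is a simple homotopy equivalence.
\end{lemma}

\begin{proof}
At each point of $\partial_-X$ some vector points out of $X$ and decreases $\delta$. Near $\delta=0$, add to the radial vector a large vector which is tangent to the sphere and decreases $\delta$. Elsewhere the radial vector works, by (1) and Euler's identity. The same holds for $X'$.

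These conditions are convex, and $\delta$ has no critical points in $Z_-$. So there is a vector field on $Z_-$ which decreases $\delta$, points out of $X$ along $\partial_-X$, and points out of $X'$ along $\partial_-X'$. It enters $Z_-$ transversely along $\partial_-X'$ and $\delta^{-1}(0)$. By compactness every trajectory runs from there to $\partial_-X$ in finite time.
\end{proof}

\section{Poincar\'e duality over the base}\label{sec:dual}

We first recall what we need from Ranicki's theory \cite{Ra}. Choose a smooth triangulation of $N$ in general position with respect to the finitely many maps to $N$ used below. Let $\sigma$ range over the closed dual cells, and write $Y_\sigma$ for the preimage of $\sigma$ under a map $Y\to N$. Let $o$ be the orientation system of $N$.

A \emph{complex over $N$} is a functor $C$ from the poset of dual cells to perfect chain complexes of abelian groups. Up to equivalence these are Ranicki's chain complexes of $(\Z,N)$-modules. Put
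\[
C\otimes_NC'=\hocolim_\sigma\ C(\sigma)\otimes C'(\sigma)\otimes o_\sigma .
\]
There is a dual complex $C^\vee$, with $C^\vee(\sigma)=C(\sigma,\partial\sigma)^{\dim\sigma-*}\otimes o_\sigma$ for the corresponding orientation of $\sigma$, such that $H_n(C\otimes_NC')$ is the group of homotopy classes of maps $C^\vee\to C'$. A \emph{symmetric} structure on $C$ is an $n$-cycle in $(C\otimes_NC)^{h\Z/2}$, and a \emph{quadratic} structure is an $n$-cycle in $(C\otimes_NC)_{h\Z/2}$. The norm map sends quadratic structures to symmetric ones. A structure is \emph{Poincar\'e} if the induced map $C^\vee\to C$ is an equivalence on every cell.

A symmetric or quadratic \emph{pair} is a map $j\colon C\to D$, a structure on $C$, and a null-homology of its image under $j$. It determines a map from $D^\vee$ to the homotopy fiber of $j$, whose cone is the \emph{effect of surgery}. The pair is Poincar\'e exactly when this cone is acyclic on every cell.

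The \emph{assembly} of $C$ is the homotopy colimit of $C$ over the cells of the universal cover of $N$. It is a complex of $\Z[\pi_1N]$-modules with a preferred simple homotopy type. For the chains of a manifold over $N$ this is the usual one.

\begin{proposition}[{\cite[Chapters 9, 18, 25, Appendices A, C]{Ra}}]\label{prop:ran}
Let $p\colon L\to N$ be a simple homotopy equivalence.
\begin{enumerate}
\item[(a)] The complexes $C_L(\sigma)=C_*(L_\sigma)$ and $C_N(\sigma)=C_*(\sigma)$ are symmetric Poincar\'e. There is an orthogonal splitting $C_L\simeq C_N\oplus K$, and the symmetric structure on $K$ is the norm of a canonical quadratic structure $\psi$.
\item[(b)] Suppose that $n\geq5$ and that $(K,\psi)$ bounds a quadratic Poincar\'e pair $K\to D$ over $N$, where the assembly of $D$ is contractible with zero torsion. Then $p$ is homotopic to a homeomorphism.
\end{enumerate}
\end{proposition}

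In (b) the hypothesis makes the class of $(K,\psi)$ vanish in the relative group $\mathbb S_{n+1}(\Z,N)$ of the assembly map to simple $L$-theory, and the topological structure set of $N$ injects into that group. Our aim is to construct such a pair. The following lemma reduces this to a symmetric problem; compare \cite{We}.

\begin{lemma}\label{lem:tate}
If the assembly of $D$ is contractible, then the norm map
\[
(D\otimes_ND)_{h\Z/2}\longrightarrow(D\otimes_ND)^{h\Z/2}
\]
is an equivalence.
\end{lemma}

\begin{proof}
The Tate construction $T(A)=(A\otimes A)^{t\Z/2}$ is an exact functor of the chain complex $A$. So it commutes with finite homotopy colimits. The cone of the norm map is $\hocolim_\sigma T(D(\sigma))\otimes o_\sigma$. Let $\widehat\sigma$ range over the finitely many cells of the orientation double cover. Then
\[
\hocolim_{\widehat\sigma}T(D(\sigma))\simeq T\Bigl(\hocolim_{\widehat\sigma}D(\sigma)\Bigr)\simeq0 .
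\]
The cone is obtained from this complex by twisting with the sign representation of the deck group and taking homotopy orbits. Hence it is acyclic.
\end{proof}

A \emph{block} over $N$ is a compact manifold $Y$ of dimension $n+2k$ with the following data: an involution $\iota$; an invariant map to $N$; a decomposition $\partial Y=\partial_-Y\cup\partial_+Y$ into two submanifolds with common boundary which are exchanged by $\iota$; and a fundamental class with coefficients in $o$, on which $\iota$ acts by $(-1)^k$. A cobordism of blocks is defined in the same way, with its two ends as additional parts of the boundary. Put
\[
C_Y(\sigma)=C_{*+k}(Y_\sigma,\partial_-Y_\sigma).
\]

\begin{lemma}\label{lem:block}
A block $Y$ determines a symmetric Poincar\'e structure on $C_Y$, and a cobordism of blocks determines a symmetric Poincar\'e cobordism. For the block $X'=L\times D^{2k}$, mapped to $N$ through $p$, we have $C_{X'}\simeq C_L$, up to the sign of the structure.
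\end{lemma}

\begin{proof}
The map $z\mapsto(z,\iota z)$ sends $(Y_\sigma,(\partial Y)_\sigma)$ to $(Y_\sigma,\partial_-Y_\sigma)\times(Y_\sigma,\partial_-Y_\sigma)$, and it intertwines $\iota$ with the transposition. The Eilenberg--Zilber shuffle map is a symmetric quasi-isomorphism. Taking homotopy colimits, we obtain in the $\Z/2$-equivariant derived category a map
\[
C_{*+2k}(Y,\partial Y;o)\otimes\mathrm{sgn}^k\longrightarrow C_Y\otimes_NC_Y ,
\]
where $\mathrm{sgn}^k$ accounts for the Koszul sign of the two shifts. The fundamental class is an invariant class of degree $n$ in the source, and the source has no homology in higher degrees. So it lifts uniquely to the homotopy fixed points, and its image is a symmetric structure. On each cell the duality map is $\iota^*$ followed by the Poincar\'e--Lefschetz isomorphism
\[
H^*(Y_\sigma,\partial_+Y_\sigma\cup Y_{\partial\sigma})\cong H_{\dim\sigma+2k-*}(Y_\sigma,\partial_-Y_\sigma).
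\]
For a cobordism we apply the same construction to the relative fundamental class.

For $X'$ the equivariant map above is the tensor product of the diagonal of $L$ with the corresponding map for $D^{2k}$. The homology of $(D^{2k},\partial_-D^{2k})$ is generated by the disc $\{y=-s\}$, which meets its image under $\iota$ once, transversely. So the second factor is $\pm1\colon\Z\to\Z$.
\end{proof}

The manifolds $X$ and $X'$ of Section \ref{sec:gf} are blocks. We orient them so that $C_{X'}\simeq C_L$ with the positive sign. They are joined by the cobordism
\begin{equation}\label{eq:cob}
\X=X\times[0,1],\qquad\partial_\pm\X=(\partial_\pm X\times[0,1])\cup(Z_\pm\times1),
\end{equation}
whose ends are $X\times0$ and $X'\times1$. Since $X'$ deformation retracts equivariantly onto $L$, the maps from the two ends to $N$ extend to an invariant map on $\X$.

\begin{proposition}\label{prop:pair}
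The kernel $(K,\psi)$ of $p$ bounds a quadratic Poincar\'e pair $K\to D$ over $N$ such that the assembly of $D$ is contractible with zero torsion.
\end{proposition}

\begin{proof}
Let $D$ be the cone of $C_X\to C_\X$. Its assembly is the shifted chain complex of the pair $(\X,\partial_-\X\cup(X\times0))$ with coefficients in $\Z[\pi_1N]$. Both spaces of this pair contain $(X\times0)\cup(\partial_-X\times[0,1])$ as a simple deformation retract, the smaller one by Lemma \ref{lem:collar}. So the assembly is contractible with zero torsion.

The cobordism of Lemma \ref{lem:block} makes $j\colon C_L\to D$ a symmetric pair, and the effect of surgery on this pair is $C_X$. Indeed, duality for the cobordism identifies the fiber of $j$ with $C_\X^\vee$, and the cone of $D^\vee\to C_\X^\vee$ is $C_X^\vee\simeq C_X$. By \eqref{eq:sphere} the total homology of $C_X(\sigma)$ is $\Z$ for every $\sigma$.

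The complex $C_N$ is self-dual and equivalent to the constant functor $\Z$. So the group of homotopy classes of maps $C_N\to D$ is
\[
H_n(C_N\otimes_ND)=H_n\Bigl(\hocolim_\sigma D(\sigma)\otimes o_\sigma\Bigr)=0 .
\]
After a homotopy we may therefore assume that $j=(0,j_K)$ on $C_N\oplus K$. The splitting is orthogonal, so the given null-homology makes $j_K\colon K\to D$ a symmetric pair. If $K'$ is the effect of surgery on this pair, then the effect of surgery on $j$ is $C_N\oplus K'$. On each cell we get
\[
\Z\cong\Z\oplus H_*(K'(\sigma)).
\]
Thus $K'(\sigma)$ is acyclic, and $j_K$ is a symmetric Poincar\'e pair.

By Lemma \ref{lem:tate} its null-homology lifts to a null-homology of $(j_K)_*\psi$. The resulting quadratic pair is Poincar\'e, since this condition depends only on its norm.
\end{proof}

\section{An identity for the derivative}\label{sec:id}

From now on $\Gamma=\Z/4$, with generator $c$. Let $B$ be a finite complex. We write $\pi^0(B)$ for its unreduced stable cohomotopy ring, and $\pi^0_\Gamma(B)$ for the equivariant version, where $\Gamma$ acts trivially on $B$.

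Represent $u\in\pi^0(B)$ by a family of self-maps of $S^d$. Their fourth and second smash powers are $\Gamma$-equivariant when $c$ permutes the factors cyclically. This defines multiplicative operations
\[
P_4,P_2\colon\pi^0(B)\longrightarrow\pi^0_\Gamma(B).
\]
For a family $g\colon B\to\T_d$, the gradients $\nabla g_b$ are self-equivalences of $\R^d\setminus0$, and they define a unit $\chi(g)\in\pi^0(B)$.

\begin{proposition}\label{prop:id}
We have $P_4(\chi(g))=P_2(\chi(g))$.
\end{proposition}

\begin{proof}
Let $U=(\R^d)^4$ with the cyclic action of $\Gamma$, and let $F=g\oplus g\oplus g\oplus g$. The spaces $\Lambda(F_b)$ of Lemma \ref{lem:diag}, with the diagonal action, form a locally trivial $\Gamma$-bundle $\Lambda\to B$. For $\gamma\in\Gamma$ define the fiber-wise $\Gamma$-map
\[
\Delta_\gamma\colon B\times(U\setminus0)\to\Lambda,\qquad\Delta_\gamma(v)=(\gamma v,v).
\]
The restriction of $F_b$ to the fixed space of any subgroup is a tube function. By Lemma \ref{lem:diag}, $\Delta_1$ is an equivalence on all fixed sets in each fiber. Hence it is an equivariant fiber homotopy equivalence. So $\Delta_\gamma\simeq\Delta_1\circ w_\gamma$ for a fiber-wise $\Gamma$-self-map $w_\gamma$ of $B\times(U\setminus0)$, unique up to homotopy. Since $\Delta_{\gamma\gamma'}=(\gamma\times1)\circ\Delta_{\gamma'}$, we have $w_{\gamma\gamma'}\simeq w_\gamma\circ w_{\gamma'}$. Thus $\gamma\mapsto[w_\gamma]$ is a homomorphism to the units of $\pi^0_\Gamma(B)$.

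By compactness and homogeneity, $F(v-t\nabla F(v))<F(v)$ for all $v\neq0$ and all sufficiently small $t>0$. For such $t$ the formula
\[
\varepsilon(v,w)=w-v+t\nabla F(v)
\]
defines a $\Gamma$-map $\Lambda\to U\setminus0$. Let $\tau(\gamma)\in\pi^0_\Gamma(B)$ be the class of $\varepsilon\circ\Delta_\gamma$. Then
\begin{equation}\label{eq:tau}
\tau(\gamma)=\tau(1)\,[w_\gamma].
\end{equation}

To compute $\tau(\gamma)$, write $U=U_0\oplus U_1$, where $U_0$ is the fixed space of $\gamma$ and $U_1$ is its orthogonal complement. Denote components by subscripts. Then
\[
\varepsilon\Delta_\gamma(v)=\bigl(t\,\nabla F(v)_0,\ (1-\gamma)v_1+t\gamma\nabla F(v)_1\bigr).
\]
Divide the first component by $t$ and let $t$ tend to $0$. Then follow the homotopy
\[
\bigl(\nabla F(v_0+\lambda v_1)_0,\ (1-\lambda\gamma)v_1\bigr)
\]
from $\lambda=1$ to $\lambda=0$. All these maps are equivariant and non-zero for $v\neq0$, because $1-\lambda\gamma$ is invertible on $U_1$ and $\nabla F$ preserves $U_0$. So $\tau(\gamma)$ is the class of $\nabla F|_{U_0}$. In particular
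\[
\tau(1)=P_4(\chi(g)),\qquad\tau(c^2)=P_2(\chi(g)),\qquad\tau(c)=\tau(c^{-1}).
\]
As $\tau(1)$ is a unit, \eqref{eq:tau} and the last equation give $[w_c]=[w_c]^{-1}$. Hence $[w_{c^2}]=1$ and $\tau(c^2)=\tau(1)$.
\end{proof}

\section{The cokernel of $J$}\label{sec:cok}

A hat denotes completion at $2$. Let $SG$ and $Q_0S^0$ be the components of degree $1$ and $0$ of $QS^0$. Their homotopy groups are finite, so their completions are direct factors. Let $R$ be the $K(1)$-local sphere at $2$. It is an $E_\infty$ ring spectrum, and it is the fiber of $\psi^3-1$ on $\widehat{KO}$. We write
\[
e\colon\pi^0(B)\to R^0(B),\qquad\partial\colon\widehat{KO}{}^{-1}(B)\to R^0(B)
\]
for the unit map and the boundary map.

The Adams conjecture gives a splitting of $\widehat{SG}$ into the image and the cokernel of $J$, see \cite[Chapters V and VIII]{May} and \cite[Chapter 5]{MM}. We use it in the following form, where $Y$ is any complex of finite type.
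\begin{itemize}
\item[(J1)] There is a connected space $\CC$, and a map $i\colon\CC\to\widehat{SG}$ admitting a homotopy retraction, such that the image of $[Y,\CC]$ in $[Y,\widehat{SG}]$ is $\{u:e(u)=1\}$.
\item[(J2)] If $a\in[Y,SO]$ and $e(Ja)=1$, then $Ja=1$ in $[Y,\widehat{SG}]$.
\end{itemize}
The goal of this section is the following result.

\begin{proposition}\label{prop:cok}
Let $B$ be a finite complex and $u\in[B,SG]$. If $e(u)=1$ and $P_4(u)=P_2(u)$, then $u=1$ in $[B,\widehat{SG}]$.
\end{proposition}

The tom Dieck splitting \cite[Chapter V]{LMS} gives an exact sequence
\[
0\to\{B_+,B\Gamma_+\}\to\pi^0_\Gamma(B)\to\pi^0_{\Gamma/\langle c^2\rangle}(B)\to0,
\]
where braces denote stable maps and the last map takes geometric fixed points. For every $u\in\pi^0(B)$ the classes $P_4(u)$ and $P_2(u)$ have the same image under this map. So their difference is an element $\theta(u)\in\{B_+,B\Gamma_+\}$. Let $\mu(u)\in\pi^0(B)$ be its image under $B\Gamma\to*$. For a finite set $u$, this counts the aperiodic necklaces of length four with beads in $u$.

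The operation $\mu$ is natural and $\mu(1)=0$. Since the homotopy groups of $Q_0S^0$ are finite, it is represented by a map $\mu\colon SG\to Q_0S^0$. We use the same letter for the completion of this map.

\begin{lemma}\label{lem:pres}
If $e(u)=1$, then $e(\mu(u))=0$.
\end{lemma}

\begin{proof}
The images of $P_4(u)$ and $P_2(u)$ in $R^0(B\times B\Gamma)$ are obtained from $e(u)=1$ by power operations of $R$. So both equal $1$. Their difference is the image of $\theta(u)$ under
\[
\Sigma^\infty B\Gamma_+\longrightarrow L_{K(1)}\Sigma^\infty B\Gamma_+\longrightarrow R^{h\Gamma}.
\]
The second map is the norm, which is an equivalence by $K(1)$-local Tate vanishing \cite{HS}. Hence $\theta(u)$ vanishes in $L_{K(1)}\Sigma^\infty B\Gamma_+$, and so $\mu(u)$ vanishes in $R$.
\end{proof}

Let $V$ be an elementary abelian $2$-group, with Burnside ring $A(V)$ and augmentation ideal $I(V)$. Segal's conjecture \cite{Ca} identifies the profinite group $[BV,\widehat{Q_0S^0}]$ with $I(V)\otimes\Z_2$. An element $u\in A(V)\otimes\Z_2$ is determined by its \emph{marks} $u_H\in\Z_2$, which count the points fixed by the subgroups $H\leq V$. All marks of $u$ are congruent modulo $2$.

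\begin{lemma}\label{lem:marks}
For $u\in1+I(V)\otimes\Z_2$ and $H\leq V$ of rank $r$, we have
\[
\mu(u)_H=\frac14\Bigl(u_H^4-2^ru_H^2+\sum_{[H:H']=2}u_{H'}^2\Bigr).
\]
\end{lemma}

\begin{proof}
By continuity we may assume $u\in1+I(V)$. Represent $u$ by an equivariant self-map of a representation sphere, so that its marks are the degrees on fixed sets. Its smash powers define $P_4(u),P_2(u)\in A(V\times\Gamma)$. The difference $\Theta$ has zero marks on all subgroups containing $c^2$, so it is a virtual $\Gamma$-free set. Then $\mu(u)$ is represented by the virtual $V$-set $\Theta/\Gamma$.

For a $\Gamma$-free set, and hence for $\Theta$, the mark of the quotient at $H$ is one quarter of the sum of the marks at the graphs of all homomorphisms $H\to\Gamma$. The trivial homomorphism contributes $u_H^4-u_H^2$. Each of the other $2^r-1$ homomorphisms has image $\langle c^2\rangle$ and is determined by its kernel $H'$. It contributes $u_{H'}^2-u_H^2$.
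\end{proof}

Let $\KK(V)\subset I(V)\otimes\Z_2$ be the kernel of $e$. It is a $\Z_2$-submodule, and $[BV,\CC]=1+\KK(V)$ by (J1).

\begin{lemma}\label{lem:four}
Suppose that $z\in\KK(V)$ has zero marks on all proper subgroups of $H\leq V$. Then $z_H\in4\Z_2$. If $H$ has rank at most $1$, then $z_H=0$.
\end{lemma}

\begin{proof}
By restriction we may assume $V=H$. The case of rank $0$ is trivial. In rank $1$, the map $I(\Z/2)\otimes\Z_2\to\widehat{KO}{}^0(\R P^\infty)$ is injective and factors through $e$, so $z=0$.

In general $z_H$ is even. Let $\omega\in A(H)$ be the class of the map $-1$ on the regular representation of $H$. Its marks are $\omega_{H'}=(-1)^{[H:H']}$. So $\omega-1$ has mark $-2$ at $H$ and mark zero on all proper subgroups. If $z_H\notin4\Z_2$, then $\omega-1$ is a $\Z_2$-multiple of $z$, and hence $e(\omega)=1$. But on each skeleton of $BH$ the class $\omega$ comes from an automorphism of a vector bundle, so it lies in the image of $J$. By (J2) it equals $1$, which contradicts Segal's conjecture.
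\end{proof}

\begin{lemma}\label{lem:onto}
The map $\mu\colon1+\KK(V)\to\KK(V)$ is surjective.
\end{lemma}

\begin{proof}
The map takes values in $\KK(V)$ by Lemma \ref{lem:pres}. List the subgroups $H_1,H_2,\dots$ of $V$ by increasing rank. Let $\KK_j\subset\KK(V)$ consist of the elements with zero marks at $H_1,\dots,H_{j-1}$. Given $y\in\KK(V)$, we construct inductively $u\in1+\KK(V)$ with $y-\mu(u)\in\KK_j$. For $j=1$ take $u=1$.

Suppose that $u$ has been found for $j$, and let $H=H_j$ have rank $r$. The marks at $H$ of the elements of $\KK_j$ form an ideal $\mathfrak a$, and $\mathfrak a\subset4\Z_2$ by Lemma \ref{lem:four}. If $\mathfrak a=0$ there is nothing to do. Otherwise $r\geq2$. Replace $u$ by $u+z$ with $z\in\KK_j$. By Lemma \ref{lem:marks} this leaves the earlier marks of $\mu(u)$ unchanged, and it adds $\phi(z_H)$ to the mark at $H$, where
\[
\phi(t)=(a^3-2^{r-1}a)\,t+\bigl(\tfrac32a^2-2^{r-2}\bigr)t^2+at^3+\tfrac14t^4,\qquad a=u_H .
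\]
Since $a$ is odd and $r\geq2$, the quotient $(\phi(t)-\phi(t'))/(t-t')$ is a unit for distinct $t,t'\in4\Z_2$. So $\phi$ is an isometry of the compact space $\mathfrak a$ into itself, and is therefore onto. Hence we can choose $z$ with $y-\mu(u+z)\in\KK_{j+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cok}]
By Lemma \ref{lem:pres} and (J1) there is a map $\bar\mu\colon\CC\to\CC$ with $i\circ\bar\mu\simeq(1+\mu)\circ i$. By Lemma \ref{lem:onto} it is surjective on $[BV,\CC]$ for all $V$.

The mod $2$ cohomology of $Q_0S^0$ is that of the infinite symmetric group, and it is detected on elementary abelian $2$-groups \cite[Chapter 3]{MM}. The same then holds for the retract $\CC$. So if $0\neq x\in H^*(\CC;\F_2)$, some map $BV\to\CC$ detects $x$. This map factors through $\bar\mu$, and hence $\bar\mu^*x\neq0$. Thus $\bar\mu^*$ is injective, and it is bijective because the cohomology has finite type. As $\CC$ is simple and $2$-complete, $\bar\mu$ is a weak equivalence.

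Now let $u$ be as in the proposition. Its completion lifts to $\bar u\colon B\to\CC$. Since $\theta(u)=0$, the map $i\circ\bar\mu\circ\bar u$ is null-homotopic. As $i$ has a retraction and $\bar\mu$ is an equivalence, $\bar u$ is null-homotopic.
\end{proof}

\section{Vanishing of the twisted derivative}\label{sec:nu}

A map from a finite complex $B$ to $\tT$ is represented by a family $g$ of tube functions of positive even index, together with an orientation of the spheres $S_-(g_b)$. The class $\chi(g)$ has degree $1$ and is unchanged by our stabilization. The twisted derivative of the family is the image of $\chi(g)$ under $SG\to G/O$.

\begin{lemma}\label{lem:index}
For every $g\colon B\to\tT$ there is $\xi\in[B,\widehat{BSO}]$ with $e(\chi(g))=1+\partial(\eta\xi)$.
\end{lemma}

\begin{proof}
We may assume that $B$ is a compact manifold and that $g$ is smooth away from the origin. Let $\tau\in\pi^0(B)$ be the Becker--Gottlieb transfer of the smooth bundle $S_-(g)\to B$, followed by projection to a point. The field $\nabla g$ points into the unit ball exactly on the interior of $S_-(g)$, and its component tangent to the sphere points out of $S_-(g)$ along $\partial S_-(g)$. Extend the field over an outer collar by making its radial component positive. The new zeros are those of the tangential component on $S_-(g)$. The fiber-wise Poincar\'e--Hopf theorem \cite{BM} then gives $\chi(g)+\tau=1$.

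The index theorem of Dwyer, Weiss and Williams \cite{DWW} states that, for a smooth bundle of compact manifolds with free homology, the image of $\tau$ in $K(\Z)^0(B)$ is the alternating sum of the homology local systems. Our fibers are oriented homotopy spheres of odd dimension, so this sum is zero. Hence $\chi(g)-1$ maps to zero in $K(\Z)^0(B)$.

Let $R'$ be the fiber of the composite of $\psi^3-1\colon\widehat{KO}\to\widehat{KO}$ with complexification. The real realization and the Brauer lift over $\F_3$ give a map of spectra $K(\Z)\to R'$ which preserves the rank, see \cite{Bo} and \cite[Section 3]{Ro}. Since the rank identifies $\pi_0R'$ with $\Z_2$, the composite $\mathbb S\to K(\Z)\to R'$ agrees with $\mathbb S\to R\to R'$. The fiber of complexification is $\eta\colon\Sigma\widehat{KO}\to\widehat{KO}$. So the fiber of $R\to R'$ is $\partial\circ\eta\colon\widehat{KO}\to R$. We conclude that
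\[
e(\chi(g))-1=\partial(\eta\xi)\quad\text{for some }\xi\in\widehat{KO}{}^0(B).
\]

The map $\partial$ is injective on $\pi_1\widehat{KO}$ and $\pi_2\widehat{KO}$. Restricting to a point shows that $\xi$ has even rank, so we may assume that its rank is zero. On a circle in $B$ the class $\chi(g)-1$ is detected in $KO$, where the image of $\partial$ vanishes. So $\partial(\eta\xi)=0$ on every circle, and hence $w_1(\xi)=0$.
\end{proof}

We use two standard properties of the completion $\widehat Y$ of a simple space of finite type \cite{Su}. First, $[B,\widehat Y]$ is compact for a finite complex $B$, and maps from any complex to $\widehat Y$ are classified by compatible homotopy classes on finite subcomplexes. Second, mod $2$ homology equivalences induce bijections on $[-,\widehat Y]$.

For each finite subcomplex of a CW model of $\tT$, the classes $\xi$ in Lemma \ref{lem:index} form a non-empty compact set. So we can choose them compatibly. We obtain a map
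\[
\xi\colon\tT\to\widehat{BSO}\qquad\text{with}\qquad e(\chi(g))=1+\partial\bigl(\eta\cdot(\xi\circ g)\bigr)
\]
for all maps $g$ from finite complexes to $\tT$.

\begin{lemma}\label{lem:atomic}
The restriction $\xi_0\colon BSO\to\widehat{BSO}$ of $\xi$ to the fiber in \eqref{eq:fib} is a mod $2$ homology equivalence.
\end{lemma}

\begin{proof}
Let $\R^9$ act on $\R^{16}$ by Clifford multiplication with symmetric matrices, and consider the forms $q_x(v)=\frac12\langle xv,v\rangle$ for $x\in S^8$. Their gradients represent the generator of $\pi_8SO=\Z/2$ \cite{ABS}, on which $J$ is non-zero \cite{Ad}. By (J2) we have $e(\chi(q))\neq1$. So $\xi_0\circ q$ is an odd multiple of the generator of $\pi_8\widehat{BSO}$, and it has $w_8\neq0$. Therefore $\xi_0^*w_8$ is indecomposable.

The indecomposables of $H^*(BSO;\F_2)$ have the basis $w_i$, $i\geq2$. Write $\xi_0^*w_i\equiv\lambda_iw_i$ with $\lambda_i\in\F_2$. Wu's formula
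\[
Sq^jw_i\equiv\tbinom{i-1}{j}w_{i+j}
\]
shows that $\lambda_i=\lambda_{i+j}$ when $j$ is the largest power of $2$ dividing $i-1$. Repeating this step, $i-1$ eventually runs through all large powers of $2$. So all $\lambda_i$ equal $\lambda_8=1$. Thus $\xi_0^*$ is surjective, and hence bijective.
\end{proof}

\begin{proposition}\label{prop:nu}
For every map $m$ from a finite complex to $\M$, the composite $\nu\circ m$ is null-homotopic.
\end{proposition}

\begin{proof}
Let $g\colon B\to\tT$ with $B$ finite. By Lemma \ref{lem:atomic}, $\xi_0$ is a $2$-completion, so the classes $\xi_0\circ q$ with $q\in[B,BSO]$ are dense in $[B,\widehat{BSO}]$. Multiplication by $\eta$ vanishes on the open subgroup of multiples of $2$. Hence there is a family $q$ of quadratic forms with $e(\chi(q))=e(\chi(g))$.

The class $u=\chi(g)\chi(q)^{-1}$ satisfies $e(u)=1$. It satisfies $P_4(u)=P_2(u)$ by Proposition \ref{prop:id} and multiplicativity. By Proposition \ref{prop:cok} we get $\chi(g)=\chi(q)$ after completion. Now $\chi(q)$ comes from $SO$. So the completed map $\widehat\nu\colon\M\to\widehat{G/O}$ is null on all finite subcomplexes of $\tT$, and hence on $\tT$.

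By \eqref{eq:fib}, Lemma \ref{lem:atomic} and the Serre spectral sequence, the map
\[
\tT\longrightarrow\M\times\widehat{BSO}
\]
is a mod $2$ homology equivalence. So the pull back of $\widehat\nu$ to $\M\times\widehat{BSO}$ is null, and therefore $\widehat\nu$ is null. It follows that $\nu\circ m$ has odd order in the finitely generated group of maps to $G/O$. It is also $2$-torsion by Proposition \ref{prop:input}, so it vanishes.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The map $p$ is a simple homotopy equivalence by \cite{AK}. Now combine Proposition \ref{prop:pair} with Proposition \ref{prop:ran}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Combine Proposition \ref{prop:input}(c) with Proposition \ref{prop:nu}.
\end{proof}

For Theorem \ref{thm:3} we need to choose the normal cobordism with some care.

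\begin{lemma}\label{lem:sign}
If $N$ is oriented and $n=4j-1$, then there is a smooth normal cobordism $W$ from $p$ to the identity of $N$ with $\sign W=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:rat} the oriented bordism group $\Omega_n(\M)$ is torsion. So for some $r\geq1$ there is a compact connected oriented manifold $B$, whose boundary consists of $r$ copies of $N$, and a map $B\to\M$ which restricts to $m$ on each copy. Taking connected sums with copies of $\pm\mathbb CP^{2j}$, we arrange that $\sign B=0$. Let $\overline B$ be obtained from $B$ by identifying the $r$ copies of $N$. The map to $\M$ gives $E$, $s_\infty$ and $\delta_\infty$ over $\overline B$. By Proposition \ref{prop:nu}, for large $k$ there is a trivialization of $E$ over $\overline B$ in which $s_\infty$ is fiber homotopic to the identity of $\R^k\setminus0$.

Choose $\delta$ over $N$ as in Proposition \ref{prop:odd}. Extend it to a smooth odd function on the ball bundle $X_B$ over $B$ which satisfies (1). After a perturbation $s$ is transverse to $0$, so $L_B=s^{-1}(0)$ is a manifold bounded by $r$ copies of $L$. We modify $\delta$ to equal $\langle s,y\rangle$ on a tubular neighborhood $X'_B=L_B\times D^{2k}$. There are no critical points on $\{y=0\}$ outside $L_B$, and $\iota$ acts freely on $\{y\neq0\}$. So after a further odd perturbation $0$ is a regular value of $\delta$ outside $L_B$. All this is done relative to $\partial B$.

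Formula \eqref{eq:cob} now makes sense over $B$. It exhibits the union of $X_B$, $X'_B$ and $r$ copies of $\X$ as a null-cobordant block of dimension $4j+2k$. Forget the maps to the base. By the construction of Lemma \ref{lem:block}, these pieces give $4j$-dimensional symmetric Poincar\'e pairs over $\Z$, with intersection forms $\langle a\cup\iota^*b,[\,\cdot\,]\rangle$. By cobordism invariance and Novikov additivity their signatures, with suitable signs, add up to zero.

The signature of $\X$ is zero, since all the homology of $(\X,\partial_-\X)$ comes from the end $X$. The signature of $X'_B$ is $\pm\sign L_B$. By \eqref{eq:sphere}, which holds over $B$, the pair $(X_B,\partial_-X_B)$ has a Thom class $U$. By duality $U\cup\iota^*U$ generates the top relative cohomology of each fiber. So the signature of $X_B$ is $\pm\sign B=0$. We conclude that $\sign L_B=0$.

Over $\overline B$ there is a homotopy from $s$ to the identity of $\R^k$ which has no zeros on the sphere bundle of $E$. Make it transverse to $0$, first over $N$ and then over $B$. Its zero set over $N$ is a normal cobordism $W$ from $p$ to the identity. Its zero set over $B$ is an oriented manifold whose boundary is the union of $L_B$, $B$ and $r$ copies of $W$. Therefore
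\[
r\sign W=\pm(\sign L_B-\sign B)=0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Put $\pi=\pi_1N$. Since $\pi$ has odd order, $N$ is orientable. By Theorem \ref{thm:2} there is a smooth normal cobordism $W$ from $p$ to the identity. If $n\equiv3\pmod4$ we choose it as in Lemma \ref{lem:sign}. Its surgery obstruction gives $x\in L^s_{n+1}(\Z[\pi])$, and the class of $p$ in the smooth structure set is obtained from the identity by the action of $x$ \cite[Chapter 10]{Wall}.

By Theorem \ref{thm:1} the element $x$ acts trivially in the topological structure set. So it lies in the image of the assembly map, which factors through the $L$-homology of $B\pi$ \cite[Chapter 18]{Ra}. The reduced $L$-homology of $B\pi$ is odd torsion, and the $L$-groups of a finite group have no odd torsion \cite{WallVI}. Hence $x$ lies in the summand $L_{n+1}(\Z)$.

If $n$ is even, this group is zero. If $n\equiv3\pmod4$, then $x=\pm\frac18\sign W=0$. In both cases the $s$-cobordism theorem shows that $p$ is homotopic to a diffeomorphism. If $n\equiv1\pmod4$, then $L_{n+1}(\Z)=\Z/2$, and its generator acts by connected sum with the Kervaire sphere.
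\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cot}]
A symplectomorphism $T^*N'\to T^*N$ embeds $N'$ as a Lagrangian in $T^*N$, and this embedding is an isomorphism on $H^1(-;\R)$. Translating it by a suitable closed $1$-form on $N$ makes it exact. Now apply Theorems \ref{thm:1} and \ref{thm:3}.
\end{proof}

\end{document}
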